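\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Derivatives of $L$-functions]{Simple and Critical Zeros of Derivatives of $L$-functions of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conrey proved in 1983 that the proportion of zeros of the $k$-th derivative of the Riemann $\xi$-function which are simple and on the critical line tends to $1$ as $k\to\infty$. His proof rests on a mollified second moment, and no such moment is known in degree three or more. We prove the corresponding theorem, unconditionally, for the Dedekind zeta-function of every abelian number field, and for every finite product of Dirichlet $L$-functions and $L$-functions of holomorphic newforms with trivial nebentypus. The exceptional proportion is exponentially small in $k$. We also show that, outside such a proportion, the gap from a zero to the next one is close to the average gap.
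\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Write $s=\sigma+it$, and let $\xi(s)$ be a completed $L$-function. If the Riemann Hypothesis holds for $\xi(s)$, then it holds for every derivative $\xi^{(k)}(s)$. Without any hypothesis, one asks what proportion of the zeros of $\xi^{(k)}(s)$ can be shown to be simple and on the line $\sigma=1/2$, and whether this proportion tends to $1$ as $k$ grows.

For the Riemann zeta-function, Levinson \cite{Lev74} showed in 1974 that more than $70\%$ of the zeros of $\xi'(s)$ are on the critical line. In 1983, Conrey \cite{Con83a,Con83b} showed that the proportion for $\xi^{(k)}(s)$ tends to $1$, even if only simple zeros are counted. Farmer \cite{Far94} obtained proportions of simple critical zeros for the derivatives of completed $L$-functions of holomorphic cusp forms. These papers use Levinson's method, which needs the mean square of the $L$-function times a mollifier. For a product of three Dirichlet $L$-functions this is a problem of the same type as the sixth moment of $\zeta(s)$.

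Montgomery's pair correlation method \cite{Mon73} was applied to critical zeros by Baluyot, Goldston, Suriajaya, and Turnage-Butterbaugh \cite{BGST}, under a hypothesis on the real parts of the zeros. By the work of Alp\"oge and Furman \cite{AF26} and Lamzouri \cite{Lam26}, it now shows unconditionally that more than $2/3$ of the zeros of $\zeta(s)$ are simple and critical. In degree $d$, however, the available Fourier support shrinks by the factor $d$, and the bound $2/3$ becomes $2-d-1/(3d)$, which is negative for $d\ge2$. For a product of $L$-functions one can treat the factors separately and apply Rolle's theorem. The proportion so obtained does not grow with $k$, and the zeros are counted with multiplicity, since the factors may have zeros in common.

\subsection{Repeated differentiation}
Differentiation tends to make zeros real and equally spaced; see Farmer and Rhoades \cite{FR05}. Ki \cite{Ki06} proved that the high derivatives of Riemann's $\xi$-function, suitably rescaled, converge to a cosine, and Gunns and Hughes \cite{GH19} extended this to $L$-functions of any degree. Those theorems describe a neighborhood of the central point as $k\to\infty$. They do not give a proportion of zeros, for which $k$ must be fixed while the height tends to infinity. To our knowledge, the analogue of Conrey's theorem has been open in every degree $d\ge3$. We show here that $\xi^{(k)}$ resembles a cosine at most large heights, and we do so without any moment of the $L$-function itself.

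\subsection{Statements of results}
By an \emph{$L$-function of degree $d\ge1$} we mean a Dirichlet series $F(s)$ with first coefficient $1$ and the following two properties. First, for $\sigma>1$,
\begin{equation}\label{euler}
-\frac{F'}{F}(s)=\sum_{n\ge2}\frac{\Lambda_F(n)}{n^s},\qquad |\Lambda_F(n)|\le d\,\Lambda(n).
\end{equation}
Second, there are $|\omega|=1$, $Q>0$, an integer $m\ge0$, and numbers $\mu_j$ with $\re\mu_j\ge0$, such that
\[
\xi(s):=\omega\,(s(1-s))^mQ^s\prod_{j=1}^d\Gamma\Big(\frac{s+\mu_j}{2}\Big)F(s)
\]
is entire of order one and satisfies
\begin{equation}\label{FE}
\xi(s)=\overline{\xi(1-\bar s)}.
\end{equation}
We denote the zeros of $\xi$ by $\rho=\beta+i\gamma$; they satisfy $0\le\beta\le1$. Zeros are always counted with multiplicity. Let $N_k(T)$ be the number of zeros of $\xi^{(k)}$ with ordinate in $(T,2T]$, and let $N_k^*(T)$ be the number of these which are simple and on the critical line.

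\begin{theorem}\label{thm1}
Let $F(s)$ be the Dedekind zeta-function of an abelian number field. More generally, let $F(s)$ be any finite product of $L$-functions of primitive Dirichlet characters and of holomorphic newforms with trivial nebentypus. Then there is a constant $c=c(F)>0$ such that, for every sufficiently large $k$,
\[
\liminf_{T\to\infty}\frac{N_k^*(T)}{N_k(T)}\ge 1-e^{-ck}.
\]
\end{theorem}

The only further property of $F$ that we need is a zero-density estimate of Selberg's type: for some $c_0>0$,
\begin{equation}\label{density}
\#\{\rho:\ \beta\ge\sigma,\ 0<\gamma\le T\}\ll T^{1-c_0(\sigma-1/2)}\log T
\qquad(\sigma\ge1/2,\ T\ge2).
\end{equation}
This estimate is due to Selberg \cite{Sel46} for $\zeta(s)$, and it holds for each fixed Dirichlet $L$-function; see Fujii \cite{Fuj74}. It was proved by Luo \cite{Luo95} for holomorphic eigenforms of level one, and by Beckwith, Liu, Thorner, and Zaharescu \cite[Theorem 1.1]{BLTZ} for newforms of any level with trivial nebentypus. Unlike a mean square estimate, \eqref{density} passes from the factors to their product.

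Put
\[
\cL:=\frac d2\log T,
\]
so that the average gap between ordinates in $(T,2T]$ is asymptotic to $\pi/\cL$. We say that a zero of $\xi^{(k)}$ with ordinate $g\in(T,2T]$ is \emph{$\varepsilon$-evenly spaced} if it is simple and on the critical line, no other zero of $\xi^{(k)}$ has ordinate $g$, and the next ordinate $g^+$ satisfies
\[
\Big|(g^+-g)\frac{\cL}{\pi}-1\Big|\le\varepsilon.
\]

\begin{theorem}\label{thm2}
Let $F(s)$ be an $L$-function of any degree which satisfies \eqref{density}, and let $0<\varepsilon<1$. There are positive constants $c$ and $k_0$, depending on $F$ and $\varepsilon$, with the following property. If $k\ge k_0$ and $T\ge T_0(F,\varepsilon,k)$, then at least $(1-e^{-ck})N_k(T)$ of the zeros of $\xi^{(k)}$ with ordinate in $(T,2T]$ are $\varepsilon$-evenly spaced.
\end{theorem}

\begin{remark}
The estimate \eqref{density} is not known for any primitive $L$-function of degree three or more, so for those functions Theorem \ref{thm2} remains conditional. We have not computed $c$ or $k_0$, and our results say nothing about the simple zeros of $F(s)$ itself.
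\end{remark}

\subsection{Regular heights}
Let $r>0$ and $0<\eta\le1/10$, and let $k$ be a positive integer. We call a real number $t$ a \emph{regular height} if the following two conditions hold whenever $|\tau-t|\le r$. First, $\xi(\frac12+v+i\tau)\neq0$ and
\begin{equation}\label{R1}
\Big|\frac{\xi'}{\xi}\big(\tfrac12+v+i\tau\big)-\frac kr\Big|\le\frac{\eta\sqrt k}{r}
\qquad\text{for } \frac r2\le v\le r.
\end{equation}
Second,
\begin{equation}\label{R2}
\big|\xi\big(\tfrac12+v+i\tau\big)\big|\le\big|\xi\big(\tfrac12+\tfrac r2+i\tau\big)\big|
\qquad\text{for } 0\le v\le \frac r2.
\end{equation}
These conditions allow $\xi$ to have multiple zeros, and zeros off the critical line, close to $1/2+it$. The next theorem shows that such zeros have little effect on the $k$-th derivative.

\begin{theorem}\label{thm3}
Let $\xi$ be any entire function satisfying \eqref{FE}, and let $k$ be sufficiently large in terms of $\eta$. If $t$ is a regular height, then
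\begin{equation}\label{cosine}
i^k\xi^{(k)}\big(\tfrac12+it\big)=A(t)\big(\cos\psi(t)+\theta(t)\big),
\qquad \psi(t):=\frac{k\pi}{2}+\arg\xi\big(\tfrac12+r+it\big),
\end{equation}
where $A(t)>0$ and $\theta(t)$ is real with $|\theta(t)|\le2\eta$.
\end{theorem}

\subsection{Outline for the paper}
Section \ref{sec2} contains the proof of Theorem \ref{thm3}. In Section \ref{sec3} we use the Hadamard product to count the zeros of $\xi^{(k)}$ and to obtain two inequalities from the symmetry of the zeros of $\xi$. Section \ref{sec4} bounds the large values of a sum over primes. In Section \ref{sec5} we combine these results with \eqref{density} to show that most heights are regular. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec6}.

\section{Regular Heights and Proof of Theorem \ref{thm3}}\label{sec2}

We apply Laplace's method to Cauchy's integral. Put $s_0=1/2+it$ and $s_1=s_0+r$. Then
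\[
\xi^{(k)}(s_0)=\frac{k!}{2\pi r^k}\int_{-\pi/2}^{3\pi/2}\xi(s_0+re^{i\phi})e^{-ik\phi}\,d\phi.
\]
By \eqref{FE}, we have $\xi(s_0+re^{i(\pi-\phi)})=\overline{\xi(s_0+re^{i\phi})}$. Folding the left half of the circle onto the right half therefore gives
\begin{equation}\label{half}
i^k\xi^{(k)}(s_0)=\frac{k!}{\pi r^k}\re\big(i^kI\big),
\qquad I:=\int_{-\pi/2}^{\pi/2}\xi(s_0+re^{i\phi})e^{-ik\phi}\,d\phi.
\end{equation}
If $s$ is in the rectangle on which \eqref{R1} holds, then integrating along the segment from $s_1$ to $s$ shows that
\begin{equation}\label{local}
\xi(s)=\xi(s_1)\exp\Big(\frac kr(s-s_1)+E(s)\Big),
\qquad |E(s)|\le\frac{\eta\sqrt k}{r}|s-s_1|.
\end{equation}

Suppose first that $\pi/3\le|\phi|\le\pi/2$. By \eqref{R2} and then \eqref{local},
\[
|\xi(s_0+re^{i\phi})|\le|\xi(s_0+\tfrac r2+ir\sin\phi)|\le|\xi(s_1)|\,e^{-k/2+2\eta\sqrt k}.
\]
These $\phi$ contribute $o(k^{-1/2})$ to $I/\xi(s_1)$ as $k\to\infty$.

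The arc $|\phi|\le\pi/3$ lies in the rectangle, and its contribution to $I/\xi(s_1)$ is
\[
\int_{-\pi/3}^{\pi/3}\exp\big(k(e^{i\phi}-1-i\phi)+E\big)\,d\phi,
\qquad |E|\le\eta\sqrt k\,|\phi|.
\]
On this arc $1-\cos\phi\ge0.4\,\phi^2$. Substitute $\phi=u/\sqrt k$. If $E$ is omitted, the integral is $(\sqrt{2\pi}+o(1))/\sqrt k$ by dominated convergence. Since $\eta|u|\le0.05(u^2+1)$, the error made in omitting $E$ is at most
\[
\frac1{\sqrt k}\int_{-\infty}^\infty e^{-0.4u^2}\big(e^{\eta|u|}-1\big)\,du
\le\frac{\eta\, e^{0.05}}{\sqrt k}\int_{-\infty}^\infty|u|e^{-0.35u^2}\,du
\le\frac{3.1\,\eta}{\sqrt k}.
\]
Hence, for $k$ large in terms of $\eta$,
\[
I=\sqrt{2\pi/k}\;\xi(s_1)(1+\theta_1),\qquad|\theta_1|\le2\eta.
\]
We insert this in \eqref{half} and use $i^k\xi(s_1)=|\xi(s_1)|e^{i\psi(t)}$. This proves Theorem \ref{thm3}, with $\theta(t)=\re(e^{i\psi(t)}\theta_1)$. \qed

\section{Consequences of the Hadamard Product}\label{sec3}

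From now on $\xi$ is a completed $L$-function of degree $d$. Stirling's formula gives
\begin{equation}\label{stirling}
\frac{\xi'}{\xi}(s)=\frac d2\log|t|+\frac{F'}{F}(s)+O(1)
\end{equation}
for $1/2\le\sigma\le3$ and large $|t|$, away from zeros.

\subsection{Counting the zeros of the derivatives}
Let $G\not\equiv0$ be entire of order one, with $|G(s)|=|G(1-\bar s)|$ and with all its zeros $z$ in $0\le\re z\le1$. The series $\sum_{z\ne0}\re(1/z)$ converges, so by the Hadamard product $\re (G'/G)(s)$ and $\sum_z\re(s-z)^{-1}$ differ by a constant. By symmetry both vanish on the critical line, away from the zeros. Thus
\begin{equation}\label{hadamard}
\re\frac{G'}{G}(s)=\sum_z\re\frac1{s-z},
\qquad\text{and}\qquad
\frac{|G(s)|}{|G(s')|}=\prod_z\frac{|s-z|}{|s'-z|}
\end{equation}
whenever $s-s'$ is real and $G(s')\neq0$. The following lemma is well known for the zeta-function.

\begin{lem}\label{lem1}
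For each fixed $k\ge0$, the zeros of $\xi^{(k)}$ lie in $0\le\sigma\le1$. The number with ordinate in $[t,t+1]$ is $O_k(\log(|t|+2))$, and
\begin{equation}\label{Nk}
N_k(T)=\frac{\cL T}{\pi}+O_k(T).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem1}]
Suppose that the zeros of $G=\xi^{(j)}$ lie in the strip. There is at least one zero, since otherwise $G$, and hence $\xi$, would be of exponential type, contrary to Stirling's formula on the positive real axis. By \eqref{hadamard}, $\re(G'/G)$ does not vanish outside the strip. The first assertion follows by induction.

Let $h=\xi'/\xi$. By \eqref{euler} and \eqref{stirling}, we have $h(s)=\frac d2\log|t|+O(1)$ for $3/2\le\sigma\le5/2$ and large $|t|$. By Cauchy's estimate each derivative of $h$ is bounded on $\sigma=2$. Hence $\xi^{(j)}/\xi=h^j+O_j(|h|^{j-1})$ on that line. Applying \eqref{hadamard} to $\xi^{(k)}$, we obtain for large $|t|$
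\[
\sum_{\xi^{(k)}(z)=0}\frac{2-\re z}{|2+it-z|^2}=\re\frac{\xi^{(k+1)}}{\xi^{(k)}}(2+it)=\frac d2\log|t|+O_k(1).
\]
The terms are positive, and the bound for unit intervals follows. Each term has integral $\pi$ over the real line. By the bound for unit intervals, the integral of the left side over $[T,2T]$ is therefore $\pi N_k(T)+O_k(\log^2T)$. This gives \eqref{Nk}.
\end{proof}

\subsection{Symmetric pairs of zeros}
For a zero $\rho$ of $\xi$, write $b_\rho=|\beta-1/2|$. We call $\rho$ an \emph{inner zero} if $b_\rho\le r/4$, and an \emph{outer zero} otherwise. The computation in the next lemma is the one behind Jensen's classical theorem on the critical points of real polynomials.

\begin{lem}\label{lem2}
Let $\tau$ be real, and suppose that $|\tau-\gamma|\ge b_\rho$ for every outer zero. Then \eqref{R2} holds for this $\tau$. Also, if $s=1/2+v+i\tau$ with $r/2\le v\le r$, then $\xi(s)\ne0$ and
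\begin{equation}\label{inner}
\sum_{\rho\ \mathrm{inner}}\frac1{|s-\rho|^2}\le\frac4r\,\re\frac{\xi'}{\xi}(s).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem2}]
No outer zero has ordinate $\tau$, so $\xi(1/2+v+i\tau)\ne0$ for $v\ge r/2$. The map $\rho\mapsto\rho^*=1-\bar\rho$ permutes the zeros and preserves $\gamma$ and $b_\rho$. For $s=1/2+v+i\tau$, $u=\tau-\gamma$, and $b=b_\rho$, let
\[
p_\rho(v):=|s-\rho|^2|s-\rho^*|^2=v^4+2v^2(u^2-b^2)+(u^2+b^2)^2.
\]
If $0\le v\le r/2$, then
\[
p_\rho(r/2)-p_\rho(v)=\Big(\frac{r^2}4-v^2\Big)\Big(\frac{r^2}4+v^2+2u^2-2b^2\Big)\ge0,
\]
because either $b\le r/4$ or $b\le|u|$. By \eqref{hadamard}, the fourth power of the quotient of the two sides of \eqref{R2} is $\prod_\rho p_\rho(v)/p_\rho(r/2)\le1$. This proves \eqref{R2}.

Now let $r/2\le v\le r$. For an outer zero,
\[
\re\Big(\frac1{s-\rho}+\frac1{s-\rho^*}\Big)=\frac{p_\rho'(v)}{2p_\rho(v)}=\frac{2v(v^2+u^2-b^2)}{p_\rho(v)}\ge0.
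\]
For an inner zero, $\re(s-\rho)^{-1}\ge\frac r4|s-\rho|^{-2}$. Summing over the zeros and using \eqref{hadamard} gives \eqref{inner}.
\end{proof}

\section{Large Values of a Sum over Primes}\label{sec4}

For the rest of the paper we fix $\eta$ and an $L$-function $F$ satisfying \eqref{density}. Implied constants and the positive constants $c_1,c_2,\dots$ may depend on $F$ and $\eta$, but not on $k$ or $T$. We take $k$ sufficiently large, and then $T$ sufficiently large in terms of $k$. Set
\begin{equation}\label{params}
r=\frac k{\cL},\qquad M=\lfloor c_1k\rfloor,\qquad x=e^{M/r},
\end{equation}
where $c_1\le\min(1,c_0)/(2d)$ is a small constant chosen in Lemma \ref{lem3}. Then
\begin{equation}\label{xsize}
r\log T=\frac{2k}d,\qquad x^4\le T,\qquad x^2\le T^{c_0/2},
\end{equation}
and $r\to0$ as $T\to\infty$. Define
\[
D(s):=\sum_{n\le x^2}\frac{\Lambda_F(n)}{n^s}\min\Big(1,\frac{\log(x^2/n)}{\log x}\Big)
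\]
and
\[
B_t:=\Big\{\tfrac12+v+i\tau:\ \frac r2\le v\le r,\ |\tau-t|\le2r\Big\}.
\]
We use the mean value theorem of Montgomery and Vaughan \cite{MV74} in the form
\begin{equation}\label{MV}
\int_0^{3T}\Big|\sum_{n\le T}a_nn^{-it}\Big|^2dt\ll T\sum_{n\le T}|a_n|^2.
\end{equation}
As in the work of Soundararajan \cite{Sou09} and Harper \cite{Har13}, we split the primes into ranges and take a different moment in each range.

\begin{lem}\label{lem3}
If $c_1$ is sufficiently small, then
\begin{equation}\label{Dsmall}
\max_{s\in B_t}|D(s)|\le\frac{\eta\sqrt k}{2r}
\end{equation}
for all $t\in[T,2T]$ outside a set of measure $O(Te^{-M/4})$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem3}]
On $B_t$, the squares and higher powers of primes contribute
\[
\ll1+\sum_p\frac{\log p}{p^{1+r}}\ll\frac1r,
\]
which is at most $\eta\sqrt k/(4r)$ for large $k$. For $1\le j\le2M$, let $D_j(s)$ be the part of $D(s)$ coming from the primes with $j-1<r\log p\le j$. Since $\sum_j1/(8j^2)<1/4$, it is enough to bound the measures of the sets
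\[
S_j:=\Big\{t\in[T,2T]:\ \max_{s\in B_t}|D_j(s)|>\frac{\eta\sqrt k}{8j^2r}\Big\}.
\]

Let $\ell=\lceil2M/j\rceil$, so that $2M\le j\ell\le4M$. The Dirichlet polynomial $D_j(s)^\ell$ has length at most $e^{j\ell/r}\le x^4\le T$. For $\sigma\ge1/2+r/4$, the multinomial theorem and \eqref{MV} give
\[
\int_0^{3T}|D_j(\sigma+i\tau)|^{2\ell}\,d\tau\ll T\,\ell!\,V_j^\ell,
\qquad
V_j:=\sum_{j-1<r\log p\le j}\frac{d^2\log^2p}{p^{1+r/2}}\le\frac{Cj^2e^{-j/2}}{r^2},
\]
where $C$ depends only on $d$.

At each point of $B_t$, the subharmonic function $|D_j|^{2\ell}$ is at most its average over the disc of radius $r/4$ about that point. Therefore
\[
\max_{s\in B_t}|D_j(s)|^{2\ell}\le\frac{16}{\pi r^2}\int_{r/4}^{5r/4}\int_{-3r}^{3r}\big|D_j\big(\tfrac12+v+i(t+u)\big)\big|^{2\ell}\,du\,dv.
\]
We integrate over $t$ and apply Markov's inequality. Since $\ell!\le\ell^\ell$ and $\ell\le4c_1k/j$, we find that
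\[
|S_j|\ll T\Big(\frac{64j^4r^2\ell V_j}{\eta^2k}\Big)^\ell
\le T\big(256\,Cc_1\eta^{-2}j^5e^{-j/2}\big)^\ell.
\]
Choose $c_1$ so small that the last quantity in parentheses is at most $e^{-j/4}$ for all $j\ge1$. Then $|S_j|\ll Te^{-j\ell/4}\le Te^{-M/2}$. Summing over $j\le2M$ completes the proof.
\end{proof}

\section{Most Heights are Regular}\label{sec5}

We follow Selberg's method \cite{Sel46} of approximating a logarithmic derivative by a sum over primes, after discarding the heights that are too close to zeros far from the critical line.

\begin{lem}\label{lem4}
There is a set $\mathcal E\subset[T,2T]$ of measure $O(Te^{-c_2k})$ with the following property. If $t_0\in[T,2T]\setminus\mathcal E$, then
\begin{equation}\label{approx}
\frac{\xi'}{\xi}(s)=\cL-D(s)+O(\cL e^{-c_2k})\qquad\text{for } s\in B_{t_0},
\end{equation}
and every $t$ with $|t-t_0|\le r$ is a regular height.
\end{lem}

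\begin{proof}[Proof of Lemma \ref{lem4}]
Put $\delta=e^{-c_0k/(8d)}$. Group the outer zeros according to the integer $j\ge0$ for which $j<(b_\rho-r/4)\log T\le j+1$. By \eqref{density}, the symmetry of the zeros, and \eqref{xsize},
\begin{equation}\label{outer}
\sum_{\substack{\rho\ \mathrm{outer}\\0<\gamma\le3T}}T^{c_0b_\rho/2}
\ll T^{1-c_0r/8}\log T\sum_{j\ge0}e^{-c_0j/2}\ll\delta^2\,T\log T.
\end{equation}

Let $\mathcal E_1$ be the set of $t\in[T,2T]$ such that $|t-\gamma|<b_\rho+4r$ for some outer zero. For an outer zero we have $b_\rho+4r\le17b_\rho\le9$, so only ordinates in $(0,3T]$ can occur. Since $b_\rho\ll T^{c_0b_\rho/2}/\log T$, it follows from \eqref{outer} that $|\mathcal E_1|\ll\delta^2T$.

Next let
\[
W(t):=\sum_{\substack{\rho\ \mathrm{outer}\\|t-\gamma|\ge4r}}\frac{r\,x^{2b_\rho}}{(t-\gamma)^2}.
\]
We have $\int_{|u|\ge4r}ru^{-2}\,du=1/2$ and $x^{2b_\rho}\le\min(x,T^{c_0b_\rho/2})$. Using \eqref{outer} for $0<\gamma\le3T$, and Lemma \ref{lem1} with $k=0$ for the other zeros, we obtain
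\[
\int_T^{2T}W(t)\,dt\ll\delta^2T\log T+rx\log T\ll\delta^2T\cL.
\]
Hence the set $\mathcal E_2$ of $t\in[T,2T]$ with $W(t)>\delta\cL$ has measure $O(\delta T)$. Let $\mathcal E$ be the union of $\mathcal E_1$, $\mathcal E_2$, and the exceptional set of Lemma \ref{lem3}. It has the stated measure with $c_2=\min(c_1/4,\,c_0/(8d))$.

Let $t_0\in[T,2T]\setminus\mathcal E$ and $s=1/2+v+i\tau\in B_{t_0}$. Since $t_0\notin\mathcal E_1$, every outer zero satisfies
\begin{equation}\label{far}
|\tau-\gamma|\ge|t_0-\gamma|-2r\ge\max\big(b_\rho,\tfrac12|t_0-\gamma|\big).
\end{equation}
Thus Lemma \ref{lem2} applies, and in particular $\xi(s)\ne0$. By \eqref{euler},
\[
D(s)\log x=\frac1{2\pi i}\int_{2-i\infty}^{2+i\infty}\frac{x^{z-s}-x^{2(z-s)}}{(z-s)^2}\,\frac{F'}{F}(z)\,dz.
\]
Moving the contour to the left, as in \cite[Theorem 14.20]{Tit86}, gives Selberg's formula
\begin{equation}\label{selberg}
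\frac{F'}{F}(s)=-D(s)+\frac1{\log x}\sum_\rho\frac{x^{\rho-s}-x^{2(\rho-s)}}{(\rho-s)^2}+O(1).
\end{equation}
The error term contains the residues at $0$, at $1$, and at the points $-\mu_j-2n$ with $n\ge0$, whose total is $O(x/T)$.

Recall that $1/\log x=r/M$. For an inner zero, $\re(\rho-s)\le-r/4$, so the numerator in \eqref{selberg} is at most $2x^{-r/4}=2e^{-M/4}$ in absolute value. By \eqref{inner}, the inner zeros contribute at most
\[
\frac8Me^{-M/4}\,\re\frac{\xi'}{\xi}(s).
\]
For an outer zero the numerator is at most $2x^{2b_\rho}$. By \eqref{far}, the outer zeros contribute at most $8W(t_0)/M\le8\delta\cL/M$.

Now put $\Delta=(\xi'/\xi)(s)-\cL+D(s)$. We may assume $M\ge8$, and then \eqref{stirling} and \eqref{selberg} give
\[
|\Delta|\le e^{-M/4}\big(\cL+|D(s)|+|\Delta|\big)+\delta\cL+O(1).
\]
By \eqref{Dsmall} we have $|D(s)|\le\cL$. Since $T$ is large in terms of $k$, it follows that $\Delta\ll\cL e^{-c_2k}$, which is \eqref{approx}.

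Finally, $\cL=k/r$, so $|\Delta|\le\eta\sqrt k/(2r)$ for large $k$. With \eqref{Dsmall}, this shows that \eqref{R1} holds throughout $B_{t_0}$. Lemma \ref{lem2} gives \eqref{R2} for $|\tau-t_0|\le2r$. Hence every $t$ with $|t-t_0|\le r$ is regular.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec6}

Divide $[T,2T]$ into closed blocks of length $r$, leaving a remainder of length less than $r$. Let $\mathcal G$ be the union of the blocks that are not contained in $\mathcal E$, and let $P$ be the number of connected components of $\mathcal G$. At most $|\mathcal E|/r$ blocks are omitted, so
\begin{equation}\label{G}
\big|[T,2T]\setminus\mathcal G\big|\ll Te^{-c_2k}
\qquad\text{and}\qquad
P\ll\cL Te^{-c_2k}.
\end{equation}
By Lemma \ref{lem4}, every $t\in\mathcal G$ is regular, and \eqref{approx} holds at $s=1/2+r+it$.

On each component of $\mathcal G$, choose a continuous branch of the function $\psi$ in \eqref{cosine}. By \eqref{R1},
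\begin{equation}\label{psiprime}
\psi'(t)=\re\frac{\xi'}{\xi}\big(\tfrac12+r+it\big)
\qquad\text{and}\qquad|\psi'(t)-\cL|\le\eta\cL.
\end{equation}
We call an interval $(a,a']\subset\mathcal G$ a \emph{cell} if $\psi(a)=n\pi$ and $\psi(a')=(n+1)\pi$ for some integer $n$. Since $\psi$ is increasing on each component, the cells are disjoint. Let $J$ be their number.

\begin{lem}\label{lem5}
We have $J\ge\big(1-O(e^{-c_2k/2})\big)\cL T/\pi$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem5}]
A component on which $\psi$ increases by $\Psi$ contains at least $\Psi/\pi-2$ cells. By \eqref{approx}, \eqref{G}, and \eqref{psiprime},
\[
\pi J\ge\int_{\mathcal G}\psi'(t)\,dt-2\pi P
=\cL T-\re\int_{\mathcal G}D\big(\tfrac12+r+it\big)\,dt+O(\cL Te^{-c_2k}).
\]
Termwise integration and \eqref{MV} give, respectively,
\[
\int_T^{2T}D\big(\tfrac12+r+it\big)\,dt\ll\sum_{n\le x^2}\frac1{\sqrt n}\ll T^{1/4}
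\qquad\text{and}\qquad
\int_T^{2T}\big|D\big(\tfrac12+r+it\big)\big|^2dt\ll T\cL^2.
\]
By the Cauchy--Schwarz inequality and \eqref{G}, the integral of $D$ over $[T,2T]\setminus\mathcal G$ is $O(\cL Te^{-c_2k/2})$. The same bound therefore holds for its integral over $\mathcal G$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\eta=\varepsilon/10$. For a cell $U$, let $H(U)$ be the number of zeros of $\xi^{(k)}$, on or off the critical line, whose ordinates lie in $U$. This is the analogue for a cell of the horizontal multiplicity of \cite{BGST}.

By Theorem \ref{thm3}, the real function $i^k\xi^{(k)}(1/2+it)$ has opposite signs at the two ends of a cell. Hence $H(U)\ge1$, and if $H(U)=1$ then the zero counted is simple and on the critical line. Since $\sum_UH(U)\le N_k(T)$, at most $N_k(T)-J$ cells have $H(U)\ge2$. Every cell, except the last in each component, is immediately followed by another. So the number of cells $U$ which are immediately followed by a cell $U^+$, with $H(U)=H(U^+)=1$, is at least
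\begin{equation}\label{final}
J-2\big(N_k(T)-J\big)-P\ge\big(1-O(e^{-c_2k/2})\big)N_k(T).
\end{equation}
Here we have used \eqref{Nk}, \eqref{G}, and Lemma \ref{lem5}.

Let $g\in U$ and $g^+\in U^+$ be the ordinates of the zeros in such a pair of cells. They are consecutive ordinates of zeros of $\xi^{(k)}$. By \eqref{cosine} we have $|\cos\psi|\le2\eta$ at both points. Thus, for some integer $n$, the numbers $\psi(g)$ and $\psi(g^+)$ are within $\pi\eta$ of $(n+\frac12)\pi$ and $(n+\frac32)\pi$, respectively. By \eqref{psiprime},
\[
\frac{1-2\eta}{1+\eta}\le(g^+-g)\frac{\cL}{\pi}\le\frac{1+2\eta}{1-\eta}.
\]
Both bounds are within $4\eta\le\varepsilon$ of $1$, so the zero $1/2+ig$ is $\varepsilon$-evenly spaced. For large $k$, Theorem \ref{thm2} now follows from \eqref{final} with $c=c_2/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The $L$-function of a primitive Dirichlet character is an $L$-function of degree one in our sense. The $L$-function of a holomorphic newform is one of degree two, with \eqref{euler} given by Deligne's theorem. A finite product of these is again an $L$-function. For the factors allowed in the theorem, \eqref{density} holds by the results quoted in the introduction, so it holds for the product with the smallest of the exponents $c_0$. The Dedekind zeta-function of an abelian field is a product of $L$-functions of primitive Dirichlet characters. Theorem \ref{thm1} therefore follows from Theorem \ref{thm2} with $\varepsilon=1/2$.
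\end{proof}

\end{document}
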